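\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\en}{\mathfrak e}
\newcommand{\cone}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\J}{\mathcal J}
\newcommand{\N}{\mathsf N}

\title{Logarithmic drift of quadruple junctions for vector Allen--Cahn.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a four-well potential with no symmetry, we find the behavior at infinity of every entire minimizer of the Allen--Cahn energy in $\R^3$ whose blow-downs are tetrahedral cones. Along each face the solution converges to the heteroclinic connection, centered on a cone whose vertex is at $a+b\log|x|$. The vector $b$ is given by an explicit formula in the surface tensions and the line tensions of the four triple lines. We also construct such minimizers, and we show that arbitrarily small perturbations of a symmetric potential have $b\ne0$. Their interfaces then stay within bounded distance of no cone, in contrast with the planar and the symmetric cases.
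\end{abstract}

\maketitle

\section{Introduction.}

For a potential with four wells and no symmetry, we describe at infinity the entire minimizers of the vector Allen--Cahn energy in $\R^3$ that have a quadruple junction. The six interfaces of such a solution follow a tetrahedral cone whose vertex moves like $b\log|x|$, and we compute $b$ from the potential.

To state this precisely, for $u:\Omega\to\R^m$ let
\[
E(u;\Omega)=\int_\Omega\en(u)\,dx,\qquad \en(u)=\tfrac12|\nabla u|^2+W(u).
\]
A \emph{minimizer} is a bounded map whose energy cannot be lowered by a compactly supported perturbation. It solves $\Delta u=W_u(u)$. Let $d(p,q)$ be the infimum of $\int\sqrt{2W(\gamma)}\,|\gamma'|$ over curves from $p$ to $q$. We assume the following.
\begin{itemize}
\item[(H1)] $W\in C^3(\R^m;[0,\infty))$ vanishes exactly on $P=\{p_1,\dots,p_4\}$, each $W_{uu}(p_i)$ is positive definite, and $W_u(u)\cdot u\ge0$ for $|u|\ge M$.
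\item[(H2)] The surface tensions $c_{ij}=d(p_i,p_j)$ are the edge lengths $|A_i-A_j|$ of a nondegenerate tetrahedron $A_1A_2A_3A_4$ in $\R^3$.
\item[(H3)] The connection $U_{ij}:\R\to\R^m$ of least energy from $p_i$ to $p_j$ is unique up to translation, and $U_{ij}'$ spans the $L^2$ kernel of $-\pa_s^2+W_{uu}(U_{ij})$.
\end{itemize}
The connection has energy $c_{ij}$, and we normalize it by $\int s|U_{ij}'|^2ds=0$. Condition (H2) is the one under which the cone is built in \cite{AS}. Condition (H3) is the one used for the planar problem in \cite{G2}.

Quadruple junctions were first constructed under tetrahedral symmetry by Gui and Schatzman \cite{GS}; see also \cite{AFS}. There the interfaces lie on the cone by symmetry. Without symmetry, Adimurthi and Sternberg \cite{AS} found local minimizers with a quadruple junction in a deformed ball, and proposed to construct entire minimizers of this type. They are the diffuse version of the last cone in Taylor's list \cite{T}. In the plane the theory is much further along. Minimizing triple junctions exist \cite{AG,SS}, as do certain four-junctions \cite{AFG}, and the blow-down of a triple junction is unique \cite{G1}. Geng \cite{G2} proved that along each ray the solution converges to a fixed translate of the connection, so that the interface stays within bounded distance of the triod. We show that the analogue of this last theorem fails in $\R^3$, and we find the statement that replaces it.

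The cone $\cone$ is the common boundary of the regions
\[
S_i=\{x:\ A_i\cdot x>A_j\cdot x\ \text{ for all }j\ne i\},
\]
and we put $u_0=p_i$ on $S_i$. The open face $F_{ij}$ between $S_i$ and $S_j$ has unit normal $n_{ij}=(A_j-A_i)/c_{ij}$. It is a sector of angle $\theta_{ij}<\pi$. The four edges are the rays $\R_+e_k$, where $e_k$ is the outer unit normal of the facet of the tetrahedron opposite $A_k$. An entire minimizer $u:\R^3\to\R^m$ is a \emph{quadruple junction} if
\[
\lim_{R\to\infty}\ \min_{Q\in O(3)}\int_{B_1}|u(RQx)-u_0(x)|\,dx=0 .
\]

In the plane $e_k^\perp$, the three faces that meet along $\R_+e_k$ appear as a triod. Let $\bar c_k$ be the sum of their surface tensions. Let $\mathcal V_k$ be the class of Lipschitz maps $v:e_k^\perp\to\R^m$ such that, on the sector of points closest to the leg $ij$, the difference $v(y)-U_{ij}(y\cdot n_{ij})$ and its gradient decay exponentially in $|y|$. The \emph{line tension} of the edge is
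\begin{equation}\label{tau}
\tau_k=\inf_{v\in\mathcal V_k}\ \lim_{\rho\to\infty}\big(E(v;B_\rho)-\bar c_k\rho\big).
\end{equation}
It is finite by Lemma \ref{planar}. We define
\begin{equation}\label{b}
\N=\sum_{i<j}c_{ij}\,\theta_{ij}\,n_{ij}\otimes n_{ij},\qquad
b=-\N^{-1}\sum_{k=1}^4\tau_k\,e_k .
\end{equation}
Our main result is the following.

\begin{Theorem}\label{main}
Assume {\rm(H1)--(H3)} and let $u$ be a quadruple junction. There are $Q\in O(3)$ and $a\in\R^3$ such that, for all $i\ne j$,
\begin{equation}\label{expansion}
u(Qx)-U_{ij}\big(n_{ij}\cdot(x-a-b\log|x|)\big)\longrightarrow0\quad\text{as }|x|\to\infty,
\end{equation}
uniformly on every closed cone contained in $S_i\cup F_{ij}\cup S_j\cup\{0\}$.
\end{Theorem}

Formula \eqref{expansion} describes $u$ in every direction except those of the four edges. We make no claim about a limit along an edge, where the planar junction need not be unique. The vector $b$ depends only on $W$. The only linear relation among the $e_k$ has the areas of the facets as coefficients. Hence \emph{$b=0$ if and only if the four line tensions are proportional to the areas of the four facets of $A_1A_2A_3A_4$}. In all other cases the interfaces stay within bounded distance of no tetrahedral cone.

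The next two results show that Theorem \ref{main} is not empty and that the drift occurs. The first carries out, under (H3), the construction proposed in \cite{AS}.

\begin{Theorem}\label{exist}
Under {\rm(H1)--(H3)} a quadruple junction exists.
\end{Theorem}

\begin{Theorem}\label{example}
Let $m=3$, let the wells be the vertices of a regular tetrahedron, and let $W$ satisfy {\rm(H1)--(H3)} and be invariant under the symmetries of that tetrahedron. (Such $W$ exist.) There is a nonnegative $\psi\in C_c^\infty(\R^3)$ such that, for every $\lambda>0$, the potential $W+\lambda\psi$ satisfies {\rm(H1)--(H3)} with the same $c_{ij}$ and the same $U_{ij}$, and has $b\neq0$.
\end{Theorem}

The reason for \eqref{b} is mechanical. Line tension is familiar from foams \cite{KR}. The four triple lines pull on the vertex with total force $\sum\tau_ke_k$. The faces must carry this force to infinity, and a membrane under a point load is deflected logarithmically.

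The difficulty is that the energy in $B_R$ has order $R^2$ and the line tension has order $R$, while the drift contributes only $O(1)$ on each dyadic annulus. We therefore subtract both the surface and the line energy, and prove that what remains is bounded on dyadic annuli (Proposition \ref{decay}). No monotonicity formula is used, and no uniqueness or nondegeneracy of the planar junctions.

Several ingredients come from earlier work. We use the paired calibration of Lawlor and Morgan \cite{LM}, and slicing by one-dimensional transitions as in \cite{AG,SS,G2}. Balance laws were derived from the stress tensor in \cite{Gui,AAD}. Linearization about a singular cone follows the strategy of \cite{Si,CES}. The graph Laplacian in Lemma \ref{spectrum} also appears in \cite{SvH}. Following a center through decreasing scales is the scheme of \cite{AFG}.

\medskip
\noindent\underline{Organization of the paper:} Section \ref{prelim} fixes notation and collects three tools. Section \ref{excess} introduces the excess and derives the balance of forces and torques. Theorem \ref{main} is proved in Section \ref{mainsec}, and Theorems \ref{exist} and \ref{example} in Section \ref{construct}.

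\section{Preliminaries.}\label{prelim}

\subsection{Minimizers and partitions.}
We enlarge $M$ so that it bounds the connections and the solution in Theorem \ref{main}. All minimizers are understood to satisfy $|u|\le M$, so $|\nabla u|\le C$ at unit distance from the boundary. By (H1), Dirichlet data bounded by $M$ admit such a minimizer. A minimizer in two variables is also one in three. The constants $c,C$ depend only on $W$ and $M$.

A \emph{partition map} is a map $v\in BV_{loc}$ with values in $P$. Its energy $E_0(v;O)$ is the sum over $i<j$ of $c_{ij}$ times the area in $O$ of the interface between $\{v=p_i\}$ and $\{v=p_j\}$. We write $\nu_{ij}$ for the normal of that interface pointing into $\{v=p_j\}$. We use three known facts.
\begin{itemize}
\item[(F1)] \cite{Ba} If $|u_q|\le M$, $r_q\to\infty$ and $E(u_q;r_qO)\le Cr_q^2$, then a subsequence of $u_q(r_q\,\cdot)$ converges in $L^1_{loc}(O)$ to a partition map $v$, and $E_0(v;O)\le\liminf r_q^{-2}E(u_q;r_qO)$.
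\item[(F2)] \cite[Theorem A and Section 2]{AF} For a minimizer in $B_{r+1}(x)$ with $r\geq1$, one has $E(u;B_r(x))\le Cr^2$. If $\lambda$ is small and $|u(x)-p_i|>2\lambda$, then $|\{|u-p_i|>\lambda\}\cap B_r(x)|\ge c_\lambda r^3$. So for minimizers the convergence in (F1) is locally uniform wherever $v$ is locally constant.
\item[(F3)] There is a small $\lambda_0>0$ such that, if a solution has $|u-p_i|\le\lambda_0$ in $B_r(x)$ with $r\ge1$, then $|u-p_i|+|\nabla u|\le Ce^{-cr}$ at $x$. This follows from $\Delta|u-p_i|^2\ge c|u-p_i|^2$.
\end{itemize}
We say that $u$ is \emph{within $\omega$ of $v$} in a set if $|u-v|\le\lambda_0$ at all points of the set at distance more than $\omega$ from the jump set of $v$.

For a solution, the stress tensor $T_{\alpha\beta}=\en(u)\delta_{\alpha\beta}-\pa_\alpha u\cdot\pa_\beta u$ satisfies
\begin{equation}\label{stress}
\int T:\nabla Z\,dx=0
\end{equation}
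for every compactly supported Lipschitz field $Z$. For maps bounded by $M$ and $0\le\lambda\le1$ we also have
\begin{equation}\label{convex}
\en\big((1-\lambda)v+\lambda w\big)\le(1-\lambda)\en(v)+\lambda\en(w)+C|v-w|^2 .
\end{equation}
At a large scale $R$, errors of size $O(R^{-10})$ are called \emph{negligible}. This includes $e^{-c\rho}$ when $\rho\ge R^{1/4}$. Maps that agree on overlaps up to negligible errors, together with their gradients, are patched without comment.

\subsection{Description of the cone.}
Near a face we write $x=x'+sn_{ij}$, and $\sigma(x')$ is the distance from $x'$ to the edges of the face. Near the edge $\R_+e_k$ we write $x=te_k+y$ with $y\perp e_k$, and we often drop the index $k$. There $u_0$ is a map $Y$ of $y$ alone. Its jump set is a triod with unit directions $\mu_{ij}$, and $\sigma=y\cdot\mu_{ij}$ on the leg $ij$. In sums over the three legs, the pairs are ordered cyclically so that $n_{ij}=\mu_{ij}^\perp$ for one fixed quarter turn. Then
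\begin{equation}\label{balance}
\sum c_{ij}n_{ij}=0,\qquad\sum c_{ij}\mu_{ij}=0 .
\end{equation}
Let $\Delta$ be the triangle $\{y:\ y\cdot\mu_{ij}<1\text{ for all three legs}\}$. By \eqref{balance}, small translates of $Y$ have the same energy $\bar c\rho$ in $\rho\Delta$. Fix $\Lambda$ with $(-2,2)\times2\Delta\subset B_{\Lambda/2}$ for all four edges.

Quantities $g_{ij}=-g_{ji}$ satisfy the \emph{junction condition} at an edge if $\sum c_{ij}g_{ij}=0$ there. Three numbers satisfy it at one edge exactly when $g_{ij}=z\cdot n_{ij}$ for some $z\perp e_k$. Six numbers satisfy it at all four edges exactly when $c_{ij}g_{ij}=\beta_j-\beta_i$ for some $\beta_i$, that is, when $g_{ij}=z\cdot n_{ij}$ for some $z\in\R^3$.

Fix $\kappa>0$ so small that the six \emph{wedges} $\{|s|\le\kappa\sigma(x')\}$ over the open faces are disjoint, as are the four cones $\{y\in\kappa t\Delta\}$, and that this remains true with $2\kappa$. Fix a $1$-homogeneous function $\varrho$, smooth off the origin, with $|x|/2\le\varrho\le|x|$, which equals $t$ on these cones and is independent of $s$ on each wedge. Put
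\[
K_r=\{\varrho<r\},\qquad\Theta=E_0(u_0;K_1).
\]
The constant $\delta_0>0$ is small compared with $\kappa$, $1/\Lambda$ and the number $\e_0$ of Lemma \ref{oned}. The constant $c_0>0$ is small compared with $\delta_0$.

\subsection{Three helpful tools.}

\begin{Lemma}\label{calib}
{\rm(a)} If a partition map $v$ equals $u_0(\cdot-z)$ near $\pa K_r$, with $|z|\le c_0r$, then
\[
E_0(v;K_r)=\Theta r^2+\frac12\sum_{i<j}c_{ij}\int_{K_r}|\nu_{ij}-n_{ij}|^2d\mathcal H^2 .
\]
If all four phases occur in a convex open set, and $\nu_{ij}=n_{ij}$ there, then $v$ is a translate of $u_0$ in that set.

{\rm(b)} Let $v$ be a planar partition map on $\Delta$ that equals $Y$ at distance more than $\delta\le\delta_0$ from the triod. Then $E_0(v;\Delta)\ge\bar c$. In case of equality, $v=Y(\cdot-a)$ in $\frac12\Delta$ with $|a|\le C\delta$.
\end{Lemma}

\begin{proof}
(a) Let $\Psi=A_i$ on $\{v=p_i\}$. Then $D\Psi=c_{ij}\,n_{ij}\otimes\nu_{ij}\,\mathcal H^2$ on the interface $ij$, so the last term in the formula is $E_0(v;K_r)-\operatorname{div}\Psi(K_r)$. The flux of $\Psi$ through $\pa K_r$ is the same as for $u_0$, because wherever $u_0(\cdot-z)\ne u_0$ on $\pa K_r$, the two values of $\Psi$ differ by a vector orthogonal to $\nabla\varrho$. This gives the formula.

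If $\nu_{ij}=n_{ij}$, then $D\Psi$ is symmetric and nonnegative. So $\Psi$ is the gradient of a convex function, which must be $\max_i(A_i\cdot x+\beta_i)$. Since the $A_i$ are affinely independent, $v$ is a translate of $u_0$.

(b) Let $g(r)=E_0(v;r\Delta)-\bar cr$ and suppose $g(1)\le0$. For $r\ge C\delta_0$, the side $ij$ of $r\Delta$ runs from phase $i$ to phase $j$, so $g$ is nondecreasing. By the strict triangle inequalities, $g$ grows at a definite rate at those $r$ for which some side contains a third phase. Since $g(C\delta_0)\ge-C\delta_0$, there is $r\in(\frac12,1)$ for which no side does.

Repeat (a) in $r\Delta$ with the projections of the $A_i$ on $e_k^\perp$. The flux equals that of $Y$, so $g(r)\ge0$, and hence $g(r)=g(1)=0$. The projection strictly shortens each $A_k-A_i$, so phase $k$ is absent from $r\Delta$. The convexity argument then identifies $v$.
\end{proof}

\begin{Lemma}\label{oned}
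Let $v:\R\to\overline B_M$ join $p_i$ to $p_j$ with energy at most $c_{ij}+\chi$, and let
\[
h=-\frac1{c_{ij}}\int\big(d(p_i,v)-c_{ij}1_{s>0}\big)\,ds .
\]
There is $\e_0>0$ such that $\|v-U_{ij}(\cdot-h)\|_{H^1}^2\le C\chi$ if $\chi\le\e_0$. For any $\chi$, if $v$ is within $Ce^{-c\operatorname{dist}(s,I)}$ of $p_i$ to the left and of $p_j$ to the right of an interval $I$ of length $D\ge1$, then $\|v-U_{ij}(\cdot-h)\|_{L^2}^2\le CD\chi$.
\end{Lemma}

\begin{proof}
By the strict triangle inequalities and uniqueness, minimizing sequences converge in $H^1$ after translation. Nondegeneracy then gives the standard estimate $\|v-U_{ij}(\cdot-h_*)\|_{H^1}^2\le C\chi$ for some $h_*$, when $\chi$ is small (cf.\ \cite{Sch}).

We have $\pa_sd(p_i,U_{ij})=|U_{ij}'|^2$. By our normalization, the formula for $h$ therefore returns $h_*$ when applied to $U_{ij}(\cdot-h_*)$. Put $\phi=v-U_{ij}(\cdot-h_*)$. Since $\sqrt{2W}\le C\operatorname{dist}(\cdot,P)$ on $\overline B_M$, we get $|h-h_*|\le C(\|\phi\|_{L^2}+\|\phi\|^2_{L^2})$. This proves the first claim. If $\chi>\e_0$, then $h$ is within $CD$ of $I$, and the squared distance is at most $CD$.
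\end{proof}

Let $\mathcal H$ be the space of functions $g=(g_{ij})$ on the faces that are $H^1$ on every annulus about the vertex and satisfy the junction condition along the edges.

\begin{Lemma}\label{spectrum}
There is $\alpha>0$ with the following property. Suppose that $g\in\mathcal H$, $\mathbf f\in\R^3$, and
\[
\sum_{i<j}c_{ij}\int_{F_{ij}}\nabla g_{ij}\cdot\nabla\varphi_{ij}=z\cdot\mathbf f
\]
for all $z\in\R^3$ and all $\varphi\in\mathcal H$ of bounded support that equal $z\cdot n_{ij}$ near the vertex. Suppose also that the Dirichlet integral of $g$ on $\{\lambda<|x|<2\lambda\}$ is $O(\lambda^{2+\alpha}+\lambda^{-1})$. Then
\[
g_{ij}=\big(z_0+\Omega x-\N^{-1}\mathbf f\log|x|\big)\cdot n_{ij}
\]
for some $z_0\in\R^3$ and some skew matrix $\Omega$.
\end{Lemma}

\begin{proof}
On the six arcs of $\cone\cap\mathbb S^2$, with weights $c_{ij}$, consider the form $\int|\phi'|^2$ under the junction condition. Write its eigenvalues as $\gamma^2$. The kernel consists of the constants $z\cdot n_{ij}$.

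Let $\phi$ be an eigenfunction with $\gamma>0$. The natural boundary condition says that at each vertex the three derivatives $\pa_\sigma\phi_{ij}$ agree. Hence the derivative $\psi$ of $\phi_{ij}$ in the direction $n_{ij}\times x$ is a continuous function on the graph. It satisfies $\psi''=-\gamma^2\psi$ on the arcs and $\sum c_{ij}\pa_\sigma\psi=0$ at the vertices. So $\phi\mapsto\psi$ is an injection into the corresponding eigenspace of the Kirchhoff Laplacian.

The arcs are shorter than $\pi$, so $\int(|\psi'|^2-\psi^2)$ is positive definite on functions vanishing at the four vertices. The Kirchhoff Laplacian therefore has at most four eigenvalues in $[0,1]$. The constant function and the three coordinate functions account for all four. Thus no $\gamma$ lies in $(0,1)$, and the eigenspace for $\gamma=1$ is the three-dimensional space of the functions $\Omega x\cdot n_{ij}$.

Let $\gamma_*>1$ be the next exponent and take $\alpha<2\gamma_*-2$. Separate variables. The growth bound leaves only $(z_0+\Omega x+\beta\log|x|)\cdot n_{ij}$. Testing with $\zeta(|x|)\,z\cdot n_{ij}$ for a cutoff $\zeta$ gives $-\N\beta=\mathbf f$.
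\end{proof}

\section{The excess.}\label{excess}

\subsection{Fibers.}
Fix $i<j$. A \emph{fiber} of size $\rho$ is a segment $|s|\le c\rho$ in the direction $n_{ij}$ whose two ends lie at depth comparable to $\rho$ inside $\{|u-p_i|\le\lambda_0\}$ and $\{|u-p_j|\le\lambda_0\}$ respectively. Let $f=d(p_i,u)$. At almost every point, $|\pa_vf|\le\sqrt{2W(u)}\,|\pa_vu|$ for all directions $v$. So there is a vector $G$ with $|G|^2\le2W(u)$ and $\pa_vf=G\cdot\pa_vu$. Writing $\nabla'$ for the gradient in $x'$, we obtain
\[
\mathfrak x:=\en(u)-\pa_sf\ \ge\ \tfrac12|\nabla'u|^2+\tfrac12|\pa_su-G|^2 .
\]
For tangential indices $\alpha,\beta$ it follows that $T_{\alpha\beta}=\delta_{\alpha\beta}\pa_sf+O(\mathfrak x)$ and $T_{s\alpha}=-\pa_\alpha f+O(\mathfrak x)$.

Define the excess and the height of the fiber over $x'$ by
\[
\chi_{ij}(x')=\int\mathfrak x\,ds,\qquad h_{ij}(x')=-\frac1{c_{ij}}\int(f-c_{ij}1_{s>0})\,ds,\qquad h_{ji}=-h_{ij}.
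\]
We often omit the indices. Up to errors $O(e^{-c\rho})$, (F3) gives
\begin{equation}\label{fib1}
\int\en(u)\,ds=c_{ij}+\chi,\qquad\frac12\int|\nabla'u|^2ds\le\chi,\qquad|\nabla h|\le C(\sqrt\chi+\chi),
\end{equation}
\begin{equation}\label{fib2}
\begin{gathered}
\int T_{\alpha\beta}\,ds=c_{ij}\delta_{\alpha\beta}+O(\chi),\qquad\int T_{s\alpha}\,ds=c_{ij}\pa_\alpha h+O(\chi),\\
\int s\,T_{\alpha\alpha}\,ds=c_{ij}h+O(\rho\chi)\quad\text{(no summation)}.
\end{gathered}
\end{equation}
The bound on $\nabla h$ comes from $|\nabla'f|\le\sqrt{2W}\,|\nabla'u|$ and the Cauchy--Schwarz inequality. Lemma \ref{oned} applies on each fiber with the same errors.

\subsection{Triple lines.}
The first lemma locates a triple line from an upper bound on the energy.

\begin{Lemma}\label{locate}
There are $\delta_*,C_*>0$ with the following property. Let $\xi\ge1$, and let $u$ be a minimizer that is within $\delta_*\rho_0$ of $Y$ in $B_{\Lambda\rho_0}$. Suppose that
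\[
\frac1{2\rho}\int_{-\rho}^{\rho}\Big(\int_{\rho_0\Delta}\en(u)\,dy-\bar c\rho_0\Big)dt\le\xi\qquad\text{for }1\le\rho\le\rho_0 .
\]
Then there is $a\perp e_k$, with $|a|\le\delta_0\rho_0/16$, such that $u$ is within $\delta_0\rho/4$ of $Y(\cdot-a)$ in $B_{\Lambda\rho}(a)$ for all $C_*\xi\le\rho\le\rho_0/2$.
\end{Lemma}

\begin{proof}
Let $\rho_n=(8\Lambda)^{-n}\rho_0$ and $a_0=0$. As long as $\rho_n\ge C_*\xi$, we find $a_{n+1}$ with $|a_{n+1}-a_n|\le C\delta_*\rho_n$ such that $u$ is within $\delta_*\rho_{n+1}$ of $Y(\cdot-a_{n+1})$ in $B_{\Lambda\rho_{n+1}}(a_{n+1})$. If $\delta_*$ is small, the last center serves as $a$.

Suppose $a_0,\dots,a_n$ have been found, and let $|t|<\rho_n$ and $l<n$. The region between the triangles $a_{l+1}+\rho_{l+1}\Delta$ and $a_l+\rho_l\Delta$ contains three disjoint families of fibers. By \eqref{fib1} and \eqref{balance}, its energy is at least $\bar c(\rho_l-\rho_{l+1})-Ce^{-c\rho_l}$. Summing over $l$, the energy in the prism $(-\rho_n,\rho_n)\times(a_n+\rho_n\Delta)$ is at most $2\rho_n(\bar c\rho_n+\xi+C)$.

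If no $C_*$ allowed the next step, we would have a sequence of such prisms with $\rho_n/\xi\to\infty$. By (F1) the rescaled maps converge to a partition map $v$ on $(-1,1)\times\Delta$. It has energy at most $2\bar c$, and equals $Y$ at distance more than $\delta_*$ from the jump set of $Y$. By Lemma \ref{calib}(b), almost every cross-section has energy at least $\bar c$. So equality holds, $v$ is independent of $t$, and $v=Y(\cdot-a')$ in $\frac12\Delta$ with $|a'|\le C\delta_*$. By (F2), the next step was possible after all.
\end{proof}

\begin{Lemma}\label{planar}
{\rm(a)} The infimum \eqref{tau} is finite and is attained by a minimizer $V_k\in\mathcal V_k$.

{\rm(b)} Let $v:\rho\Delta\to\overline B_M$ be Lipschitz, with $|v-Y|+|\nabla v|\le Ce^{-c\rho}$ at distance more than $2\Lambda\delta_0\rho$ from the triod. Then
\[
E(v;\rho\Delta)\ge\bar c\rho+\tau_k-Ce^{-c\rho}.
\]
\end{Lemma}

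\begin{proof}
Write $\mathcal E(v)=\lim(E(v;\rho\Delta)-\bar c\rho)$. On $\mathcal V_k$ this is the limit in \eqref{tau}. Fix $\mathcal Y\in\mathcal V_k$ with $|\mathcal Y|\le M$. By truncation, $\tau$ is the infimum of $\mathcal E$ over maps equal to $\mathcal Y$ outside a compact set.

\emph{Step 1.} Let $D_\rho$ be $\rho\Delta$ together with the three tabs $\{\rho\le\sigma<2\rho,\ |s|<\kappa\rho\}$. Let $v_\rho$ minimize the energy among maps equal to $\mathcal Y$ outside $D_\rho$. Then $\mathcal E(v_\rho)\to\tau\ge-\infty$. By (F1) and Lemma \ref{calib}(b), applied in a large triangle, $v_\rho(\rho\,\cdot)\to Y$. By (F2), the convergence is locally uniform in $D_1$ off the triod.

Let $\rho_0=\rho/(2\Lambda)$. Outside $\rho_0\Delta$, each leg is crossed by segments whose ends are exponentially close to the wells. Before the tab we take the ends well inside $D_\rho$, in the tab we take them on $\pa D_\rho$, and beyond it $v_\rho=\mathcal Y$. Hence
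\[
E(v_\rho;\rho_0\Delta)-\bar c\rho_0\le\mathcal E(v_\rho)+o(1).
\]
Lemma \ref{locate} with $\xi=C$ gives a center $a_\rho$. Using fibers once more, for each large $r$ we get
\[
E(v_\rho;a_\rho+r\Delta)-\bar cr\le\mathcal E(v_\rho)+Ce^{-cr}+o(1).
\]
So $\tau>-\infty$. A subsequence of $v_\rho(\cdot+a_\rho)$ converges to an entire minimizer $V$. For all large $r$, it is within $\delta_0r/4$ of $Y$ in $B_{\Lambda r}$ and satisfies
\begin{equation}\label{Vupper}
E(V;r\Delta)\le\bar cr+\tau+Ce^{-cr}.
\end{equation}

\emph{Step 2: proof of {\rm(b)}.} We may take $\rho$ large. Let $g(r)=E(v;r\Delta)-\bar cr-\tau$ for $r_0\le r\le\rho$, where $r_0$ is a large multiple of $\delta_0\rho$. Let $\omega$ denote errors $Ce^{-c\rho}$. The number $g'(r)$ controls the excess of the three sides of $r\Delta$, up to $\omega$.

Suppose $g'(r)\le\e_0/2$. By Lemma \ref{oned} and \eqref{convex}, we can extend $v$ from $r\Delta$ across a layer of unit width, reaching translates of the three connections at a cost $Cg'(r)+\omega$. We can then undo the translations over a long distance at arbitrarily small cost. The definition of $\tau$ gives $g(r)+Cg'(r)+\omega\ge0$. So in all cases
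\[
g'\ge\min\{\e_0/2,\ -(g+\omega)/C\}.
\]
Also $g(r_0)\ge-C\delta_0\rho$, and $\delta_0$ is small compared with $\e_0$. Hence $g(\rho/2)\ge-C$, and then $g(\rho)\ge-Ce^{-c\rho}$.

\emph{Step 3.} By (b) and \eqref{Vupper}, $E(V;r\Delta)=\bar cr+\tau+O(e^{-cr})$. So the fibers of $V$ satisfy $\int_r^\infty\chi_{ij}\,d\sigma\le Ce^{-cr}$. By \eqref{fib1}, $h_{ij}$ converges exponentially to a constant $\beta_{ij}$. By Lemma \ref{oned} and elliptic estimates, $V-U_{ij}(s-\beta_{ij})$ and its gradient decay exponentially along the leg. The flux of $Ty^\perp$ through $\pa(r\Delta)$ vanishes, and it tends to $-\sum c_{ij}\beta_{ij}$. So the $\beta_{ij}$ satisfy the junction condition, and a translate of $V$ lies in $\mathcal V_k$.
\end{proof}

\subsection{The excess in an annulus.}
For any map $v$, define
\[
X(v;r_1,r_2)=E(v;K_{r_2}\setminus K_{r_1})-\Theta(r_2^2-r_1^2)-(r_2-r_1)\sum_k\tau_k .
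\]
Let $r_1,r_2$ be comparable to $R$, and let $R^{1/4}\le\ell\le cR$. We say that a minimizer $u$ is \emph{localized with width $\ell$} if, in a larger annulus, $|u-u_0|\le\lambda_0$ wherever
\[
\operatorname{dist}(x,\cone)>\delta_0\max\{\ell,\operatorname{dist}(x,\text{edges})\}.
\]
This holds with $\ell=\delta R/\delta_0$ if $u$ is within $\delta R$ of $u_0$ and $\delta\ge R^{-1/2}$ is small. We always enlarge $\delta$ so that $\delta\ge R^{-1/2}$.

If $u$ is localized, the segments of the wedge over $F_{ij}^\ell=F_{ij}\cap\{\sigma>\ell\}$ are fibers. The energy outside these fibers and the four \emph{tubes} $\{y\in\ell\Delta\}$ is negligible. So, up to negligible errors,
\begin{equation}\label{split}
\begin{gathered}
X(u;r_1,r_2)=\sum_k\int_{r_1}^{r_2}\chi_k\,dt+\sum_{i<j}\int_{F_{ij}^\ell\cap\{r_1<\varrho<r_2\}}\chi_{ij},\\
\chi_k(t):=\int_{\ell\Delta}\en(u)\,dy-\bar c_k\ell-\tau_k\ \ge\ \frac12\int_{\ell\Delta}|\pa_tu|^2dy .
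\end{gathered}
\end{equation}
The inequality is Lemma \ref{planar}(b). Thus the excess is a sum of nonnegative terms.

Let $\U$ be the map obtained by patching $V_k(y)$ near the edges, $U_{ij}(s)$ near the faces, and $p_i$ elsewhere. We use a partition of unity that is $0$-homogeneous outside $B_1$, so the mismatches are $O(e^{-c|x|})$. For $|z|\le c_0R$, Lemma \ref{calib}(a) and \eqref{balance} give
\begin{equation}\label{model}
E(\U(\cdot-z);K_R)\le\Theta R^2+CR,\qquad X(\U(\cdot-z);r_1,r_2)\ \text{ is negligible}.
\end{equation}
Suppose $u$ is within $\delta R$ of $u_0$ in $B_{20R}$. Replace $u$ by $\U$ in an annulus, interpolating linearly in two layers of unit width. Each layer costs at most $C\delta R^2$. Minimality gives
\begin{equation}\label{apriori}
X(u;R/8,8R)\le C\delta R^2 .
\end{equation}

A field is \emph{adapted} if it depends only on $t$ in each tube and is independent of $s$ in each wedge. The next lemma expresses the balance of forces and of torques.

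\begin{Lemma}\label{laws}
{\rm(a)} Let $u$ be a minimizer in a neighborhood of $\overline K_{r_2}$, localized with width $\ell$, and put $X=1+X(u;r_1,r_2)$. Let $Z$ be adapted, equal to $z$ in $K_{r_1}$ and to $0$ outside $K_{r_2}$, with $|\nabla Z|\le1/R$. Then
\[
\Big|\sum_{i<j}c_{ij}\int_{F_{ij}^\ell}\nabla h_{ij}\cdot\nabla(Z\cdot n_{ij})-z\cdot\sum_k\tau_ke_k\Big|\le C\Big(\frac XR+\sqrt{\frac{X\ell}R}\Big).
\]

{\rm(b)} Let $u$ be a minimizer that is within $\Lambda\delta_0\rho$ of $Y$ in $B_{\Lambda\rho}$. Put
\[
X'=\int_{-\rho}^\rho\Big(\int_{2\rho\Delta}\en(u)\,dy-2\bar c\rho-\tau\Big)dt,
\]
and let $\langle h_{ij}\rangle$ be the mean of $h_{ij}$ over $\{|t|<\rho,\ \rho<\sigma<2\rho\}$. Then
\[
\Big|\sum c_{ij}\langle h_{ij}\rangle\Big|\le C\sqrt{|X'|}+Ce^{-c\rho}.
\]
\end{Lemma}

\begin{proof}
(a) We use \eqref{stress}. By \eqref{fib2}, the integral of $T:\nabla Z$ over a fiber is
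\[
c_{ij}\operatorname{div}_{F_{ij}}Z+c_{ij}\nabla h\cdot\nabla(Z\cdot n_{ij})+O(\chi/R).
\]
By \eqref{split}, its integral over a cross-section of a tube is
\[
(\bar c_k\ell+\tau_k)\,\pa_t(Z\cdot e_k)+O\Big(\frac{|\chi_k|}R+\frac1R\int_{\ell\Delta}|\pa_tu||\nabla u|\,dy\Big).
\]
The terms $\operatorname{div}_{F_{ij}}Z$ and $\bar c_k\ell\,\pa_t(Z\cdot e_k)$ add up to $\sum c_{ij}\int_{F_{ij}}\operatorname{div}_{F_{ij}}Z$, which vanishes by \eqref{balance}. The terms with $\tau_k$ integrate to $-\tau_k\,z\cdot e_k$. The energy in the tubes is at most $C(\ell R+X)$, so the Cauchy--Schwarz inequality bounds the last error as claimed.

(b) We ignore errors $O(e^{-c\rho})$. As in \eqref{split}, $X'$ bounds $\frac12\int|\pa_tu|^2$ over the prism and $\int\chi$ over the three rectangles. Since $X'\le C\rho^2$, \eqref{fib1} gives $\int|\nabla h|\le C\rho\sqrt{|X'|}$ on the rectangles.

Take $Z=\zeta(t)\psi(y)y^\perp$ in \eqref{stress}. Here $\zeta=(1-|t|/\rho)_+$, and $\psi$ equals $1$ on $\rho\Delta$, equals $0$ outside $2\rho\Delta$, and is linear in $\max y\cdot\mu_{ij}$ in between. The term containing $\zeta'$ is at most $C\int|\pa_tu||\nabla u|\le C\rho\sqrt{|X'|}$. On a leg, $y^\perp=\sigma n_{ij}-s\mu_{ij}$. By \eqref{fib2}, the term containing $\nabla\psi$ therefore equals
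\[
\frac1\rho\sum c_{ij}\iint\zeta\,(h_{ij}-\sigma\pa_\sigma h_{ij})\,d\sigma\,dt+O(|X'|).
\]
Divide by $\rho$, and use the Poincar\'e inequality to remove the weight $\zeta$.
\end{proof}

\section{The main result.}\label{mainsec}

Theorem \ref{main} rests on a bound for the excess in the best rotated frame, which we now define. Fix a smooth function $\phi\ge0$, equal to $1$ on $[\frac12,2]$ and supported in $[\frac14,4]$. Put
\[
\eta=\phi(\varrho/r),\qquad X_r(u)=\int\phi(\rho/r)\,\pa_\rho X(u;r/4,\rho)\,d\rho .
\]
Thus $X_r(u)$ is $\int\eta\,\en(u)$ minus a number that does not depend on $u$.

We say that $u$ is \emph{$\delta$-conical at scale $r$} if, for some $Q\in O(3)$, the map $u\circ Q$ is within $\delta r$ of $u_0$ in $B_{20r}$. Fix $\delta_2>0$ so small that \eqref{split} applies whenever $\delta\le\delta_2$. Let $X^*(r)$ be $2+\min X_r(u\circ Q)$, where the minimum is over all $Q$ that are allowed in this definition with $\delta=\delta_2$. Let $Q_r$ attain the minimum.

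\begin{Proposition}\label{decay}
There are $\delta_1,\rho_1,C>0$ with the following property. If $u$ is a minimizer in $B_{20R}$ that is $\delta_1$-conical at all scales in $[\rho,R]$, with $\rho\ge\rho_1$, then
\[
X^*(r)\le C\big(1+\rho^3r^{-1}+r^{2+\alpha}R^{-\alpha}\big)\qquad\text{for }\rho\le r\le R .
\]
\end{Proposition}

Before the proof we compare frames. Let $Q$ and $Q'$ be allowed at scales $r$ and $r'\in[r,2r]$. Then
\begin{equation}\label{frames1}
|Q-Q'|^2r^2\le C\big(1+X_r(u\circ Q)+X_{r'}(u\circ Q')\big).
\end{equation}
Indeed, consider a box of size $cr$ in the middle of a face. By \eqref{fib1}, the right side bounds the integral over the box of $|\pa_vu|^2$ for every unit vector $v$ tangent to the face in either frame. On the other hand $\int|\nabla u|^2\ge cr^2$ in the box, because $\int\sqrt{2W}\,|\pa_su|\,ds\ge c_{ij}/2$ on each fiber and $\int W\le Cr^2$. So $|Qn_{ij}-Q'n_{ij}|^2r^2$ is bounded as claimed, for every face.

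Next suppose that the identity is allowed at scale $r$, and let $\Omega$ be skew. Taylor's formula for $\eta(e^{-\Omega}x)$ and \eqref{stress} with $Z=\eta\,\Omega x$ give
\begin{equation}\label{frames2}
X_r(u\circ e^{\Omega})=X_r(u)-\int\pa_{\Omega x}u\cdot\pa_{\nabla\eta}u+O(|\Omega|^2r^2).
\end{equation}
The field $\nabla\eta$ is tangential in the wedges and parallel to $e_k$ in the tubes, and $|\phi'|^2\le C\phi$. So the middle term is at most $C|\Omega|r\,(1+X_r(u))^{1/2}$. Consequently
\begin{equation}\label{frames3}
X_r(u\circ Q)\le C\big(X^*(r)+|Q-Q_r|^2r^2\big)
\end{equation}
for $Q$ near $Q_r$.

If $u$ is $\delta$-conical with $\delta$ small, then \eqref{apriori} and \eqref{frames1} show that $X^*(r)\le C\delta r^2$ and that $u\circ Q_r$ is within $C\sqrt\delta\,r$ of $u_0$. In particular $Q_r$ is an interior minimum.

\subsection{A gluing lemma.}
This is the only place where minimality is used with precision $O(1)$.

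\begin{Lemma}\label{glue}
Let $R$ be large and $R^{-1/2}\le\delta\le\e^2\le c_0$. Let $u$ be a minimizer that is within $\delta R$ of $u_0$ in $B_{20R}$. Put $\ell=\delta R/\delta_0$ and $X=1+X(u;R/2,4R)$. For a set of radii $r\in(R,2R)$ of measure at least $R/2$, the following hold. Here
\[
S(z)=\max_{i<j}\ \sup_{F_{ij}^\ell\cap\pa K_r}|h_{ij}-z\cdot n_{ij}|.
\]
\begin{itemize}
\item[(i)] On each arc $F_{ij}^\ell\cap\pa K_r$, one has $|h(x)-h(\tilde x)|\le C\sqrt{X|x-\tilde x|/R}+CX/R$.
\item[(ii)] There is $z$ with $|z|\le C\sqrt\delta R$ and $S(z)\le C\sqrt X$.
\item[(iii)] Let $|z|\le c_0R$. Each of the layers $\{r<\varrho<r+\e R\}$ and $\{r-\e R<\varrho<r\}$ carries a map that equals $u$ on $\pa K_r$, equals $\U(\cdot-z)$ on the other boundary, and has excess at most $C(1+\e X+S(z)^2/\e)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\xi=CX/R$. By \eqref{apriori},
\begin{equation}\label{xi}
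\xi\le C\delta R,\qquad\xi^2\le C\delta X .
\end{equation}
Choose $r$ such that the mean of $|\pa_\rho X(u;R/2,\rho)|$ is at most $\xi$ on every interval centered at $r$ of length at most $R$. The maximal inequality gives the stated measure of such $r$. Then $\int\chi\le C\xi$ along each arc, and (i) follows from \eqref{fib1}.

\emph{Step 1: paths on $\Sigma=\pa K_r$.} The surface $\Sigma$ is planar near each edge, and over each arc it is a cylinder ruled by fibers. For a map $G$ on $\Sigma$ we consider ten numbers. Four are $E(G;\rho\Delta)-\bar c_k\rho-\tau_k$ with $\rho=\kappa R/4$. The other six are the energies of $G$ over the remaining parts of the arcs, minus $c_{ij}$ times their lengths. Let $\J(G)$ be the sum of the positive parts of these numbers. Then $\J(u)\le C\xi$.

The flow of $\nabla\varrho/|\nabla\varrho|^2$ is a translation near the edges and commutes with translations along fibers. Through this flow, a path $(G_\lambda)_{0\le\lambda\le\e R}$ of maps on $\Sigma$ defines a map on either layer. All our maps differ negligibly from $u_0$ at distance more than $Cc_0R$ from $\cone$. Splitting as in \eqref{split}, the excess in the layer is at most
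\begin{equation}\label{path}
1+C\int\Big(\J(G_\lambda)+\|\pa_\lambda G_\lambda\|_{L^2(\Sigma)}^2\Big)d\lambda .
\end{equation}

\emph{Step 2: the centers.} At each edge, apply Lemma \ref{locate} about $t=r$, with $\rho_0=\delta R/\delta_*$ and with $\xi+C$ in place of $\xi$. We obtain a center $a_k$ with $|a_k|\le C\delta R$. Near this edge we now measure $y$, $\sigma$ and $h$ from $a_k$. Put
\[
L=C_*(\xi+C),\qquad L_1=L+R^{1/4}\le C\delta R .
\]
For $L\le\rho\le cR$, the map $u$ is within $\delta_0\rho/4$ of $Y$ in the ball of radius $\Lambda\rho$ about the new origin. So on $\Sigma$ there are fibers for all $\sigma\ge L$, with $|h|\le C\delta_0\sigma$. Lemma \ref{planar}(b), applied to $\rho\Delta$, gives
\begin{equation}\label{tail}
\int_{\rho<\sigma<cR}\chi\,d\sigma\le C\xi+Ce^{-c\rho}\qquad\text{on }\Sigma,\quad\rho\ge L .
\end{equation}
Summing \eqref{fib1} over dyadic intervals, we get
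\begin{equation}\label{osc}
|h(\sigma)-h(2L_1)|\le C\sqrt{\xi L_1}+Ce^{-c\sigma}\qquad\text{for }L\le\sigma\le2L_1 .
\end{equation}

Now apply Lemma \ref{laws}(b) with $\rho=L_1$. By the choice of $r$, and since fibers carry nonnegative excess, $|X'|\le C\xi L_1$. Integrating $\pa_th$ and using \eqref{osc}, we see that $\langle h_{ij}\rangle$ differs from the value $h_{ij}(2L_1)$ on $\Sigma$ by at most $C\sqrt{\xi L_1}$. Hence there is $a_k'\perp e_k$ with
\[
|a_k'\cdot n_{ij}-h_{ij}(2L_1)|\le C\sqrt{\xi L_1},\qquad|a_k'|\le C\delta_0L_1 .
\]

\emph{Step 3: a model close to $u$.} Cut the part $\sigma\geq 2L_1$ of each arc into intervals of length comparable to $L_1$. Let $w_{ij}$ be the continuous piecewise affine function that agrees with $h_{ij}$ at their endpoints and equals $a_k'\cdot n_{ij}$ for $\sigma\le L_1$. Let $G$ equal $V_k(y-a_k')$ on the triangles $L_1\Delta$, equal $U_{ij}(s-w_{ij})$ over the rest of the arcs, and equal the wells elsewhere.

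On one of these intervals $I$, the oscillation of $h$ is at most $C(L_1\int_I\chi)^{1/2}$, because $\int_I\chi\le C\xi\le CL_1$. Therefore
\begin{equation}\label{w}
\J(G)\le C\xi,\qquad\int|w'|^2\le C\xi,\qquad\int_{\sigma\ge2L_1}|h-w|^2\le C\xi L_1^2 .
\end{equation}
The oscillation of each $w_{ij}$ is at most $C\sqrt X$, and its end values satisfy the junction conditions. This gives (ii). Moreover, in the original coordinates,
\begin{equation}\label{Stilde}
\sup|w_{ij}-z\cdot n_{ij}|\le S(z)+C\sqrt{\delta X}.
\end{equation}

We claim that
\begin{equation}\label{L2}
\|u-G\|_{L^2(\Sigma)}^2\le C+C\sqrt\delta\,X .
\end{equation}
Consider first $\sigma\ge2L_1$. By Lemma \ref{oned}, a fiber contributes at most
\[
C\delta R\chi+C\min\{|h-w|,|h-w|^2\}.
\]
The first term integrates to $C\delta X$. By \eqref{w}, the second integrates to at most $C\min\{L_1\sqrt X,\xi L_1^2\}$. We distinguish two cases.

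If $\xi\ge R^{1/4}$, then $L_1\le C\xi\le C\sqrt{\delta X}$ by \eqref{xi}. So $L_1\sqrt X\le C\sqrt\delta X$, and the triangles $2L_1\Delta$ have area at most $C\delta X$. This proves \eqref{L2}.

If $\xi<R^{1/4}$, then $\xi L_1^2\le CXR^{-1/2}\le C\delta X$, and it remains to treat $2L_1\Delta$. By \eqref{osc}, $|a_k'|\le C(L+\sqrt{\xi L_1})$. A triangle whose size is a large multiple of this bound has area at most $C(1+\xi L_1)$. Outside that triangle, $G=U_{ij}(s-w)+O(e^{-c\sigma})$. By Lemma \ref{oned} and \eqref{osc}, a fiber there contributes at most $C(\sigma\chi+\xi L_1+e^{-c\sigma})$. By \eqref{tail}, the total is at most $C(1+\xi L_1^2)$. This proves \eqref{L2} again.

\emph{Step 4: the path.} First move linearly from $u$ to $G$ in unit time. By \eqref{convex}, \eqref{w} and \eqref{L2}, this contributes $C(1+\xi+\sqrt\delta X)$ to \eqref{path}.

Next, in half of the remaining time, move each $w_{ij}$ linearly to the function that keeps its end values within distance $\kappa R/2$ of the edges and is affine in between. In the other half, move these functions and the four centers linearly to those of $\U(\cdot-z)$. During both stages $\J\le C\xi$, and
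\[
\|\pa_\lambda G_\lambda\|^2_{L^2}\le CR\,(\e R)^{-2}\sup|w_{ij}-z\cdot n_{ij}|^2 .
\]
By \eqref{Stilde}, these stages contribute $C\e X+C(S(z)^2+\delta X)/\e$. Since $\delta\le\e^2$, (iii) follows.
\end{proof}

\subsection{Linearization.}

\begin{Lemma}\label{linear}
Let $u_q$ be minimizers with heights $h^q$. Let $r_q\to\infty$, $1\le N_q=o(r_q)$ and $1/N_q\to\vartheta$. Suppose that for every $\lambda>0$ the map $u_q$ is within $o(r_q)$ of $u_0$ in $B_{\lambda r_q}$, and that
\[
\limsup_q N_q^{-2}X_{\lambda r_q}(u_q)\le C(\lambda^{2+\alpha}+\lambda^{-1}).
\]
Then, along a subsequence, there are $z_q=o(r_q)$ and a skew matrix $\Omega$ such that
\[
N_q^{-1}\big(h^q_{ij}(r_qx)-z_q\cdot n_{ij}\big)\to(\Omega x+\vartheta b\log|x|)\cdot n_{ij}\qquad\text{in }L^1_{loc}(F_{ij}).
\]
The gradients, extended by zero to the strips where they are undefined, converge weakly in $L^1$ on annuli. The Dirichlet integral of the limit on $\{\lambda<\varrho<2\lambda\}$ is at most $C\limsup N_q^{-2}X_{\lambda r_q}(u_q)$.
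\end{Lemma}

\begin{proof}
Each $u_q$ is localized with width $o(r_q)$. Split the gradient of $N_q^{-1}h^q(r_q\,\cdot)$ according to whether $\chi\le1$ or $\chi>1$. By \eqref{fib1}, on each annulus the first part is bounded in $L^2$, and the second is $O(N_q/r_q)=o(1)$ in $L^1$. After subtracting a constant on each face, we obtain a limit $g$ that is $H^1$ up to the edges and has the stated Dirichlet bound.

Apply Lemma \ref{laws}(b) with $\rho=\e r_q$ to consecutive boxes along an edge. For any fixed interval $I$, the mean of $\sum c_{ij}h^q_{ij}$ over $\{t\in r_qI,\ \e r_q<\sigma<2\e r_q\}$ is at most $C_I\sqrt\e\,N_q$. So the subtracted constants satisfy the four junction conditions up to $O(N_q)$, and we may take them of the form $z_q\cdot n_{ij}$. Letting $q\to\infty$ and then $\e\to0$ shows that $g\in\mathcal H$.

Let $\varphi$ be a Lipschitz test function as in Lemma \ref{spectrum} that depends only on $t$ near the edges. Such functions are dense, and each has the form $Z\cdot n_{ij}$ for an adapted field $Z$. Apply Lemma \ref{laws}(a) to $Z(\cdot/r_q)$ and divide by $N_q$. The error tends to zero. So $g$ satisfies the hypothesis of Lemma \ref{spectrum} with $\mathbf f=\vartheta\sum\tau_ke_k$. Finally, absorb $N_qz_0$ into $z_q$.
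\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
Suppose not. Then there are minimizers $u_q$ that are $o(1)$-conical at all scales in $[\rho_q,R_q]$, with $\rho_q\to\infty$, for which the supremum of $X^*/\omega_q$ tends to infinity. Here
\[
\omega_q(r)=1+\rho_q^3r^{-1}+r^{2+\alpha}R_q^{-\alpha}.
\]
Choose $r_q$ where at least half of the supremum is attained, and put $N_q^2=X^*(r_q)$. Then $N_q\to\infty$. Since $X^*(r)=o(r^2)$, we also have $N_q=o(r_q)$, $r_q/\rho_q\to\infty$ and $R_q/r_q\to\infty$. For each $\lambda>0$ and large $q$,
\[
X^*(\lambda r_q)\le2N_q^2\max\{\lambda^{2+\alpha},\lambda^{-1}\}.
\]
Rotate so that $Q_{r_q}=I$. Summing \eqref{frames1} over dyadic scales gives
\[
|Q_{\lambda r_q}-I|\le C(N_q/r_q)\max\{\lambda^{\alpha/2},\lambda^{-3/2}\}.
\]
By \eqref{frames3}, Lemma \ref{linear} applies with $\vartheta=0$. Its limit is $g_{ij}=\Omega x\cdot n_{ij}$.

We claim that $g=0$. Since the identity is an interior minimum, \eqref{frames2} gives
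\[
\int\pa_{\Omega x}u_q\cdot\pa_{\nabla\eta}u_q=0 .
\]
The tubes contribute $o(r_qN_q)$ to this integral. By \eqref{fib2}, the fibers contribute $-\sum c_{ij}\int(\Omega x\cdot n_{ij})\nabla h^q\cdot\nabla\eta+O(N_q^2)$. Divide by $r_qN_q$ and pass to the limit. With $\eta=\phi(\varrho)$ we get $\sum c_{ij}\int g\nabla g\cdot\nabla\eta=0$. Testing the equation for $g$ with $\eta g$ now gives $\sum c_{ij}\int\eta|\nabla g|^2=0$, so $g=0$.

Fix a small $\e$. By Fubini's theorem we can choose radii $r_q^-\in(r_q/8,r_q/4)$ and $r_q^+\in(4r_q,8r_q)$ as in Lemma \ref{glue}, on whose arcs $N_q^{-1}(h^q_{ij}-z_q\cdot n_{ij})$ tends to zero in $L^1_{loc}$ after rescaling. By (i) of that lemma, $S(z_q)=o(N_q)$ for both radii. Between them, replace $u_q$ by the two layers from (iii) and by $\U(\cdot-z_q)$. Minimality and \eqref{model} give
\[
N_q^2\le3+X(u_q;r_q^-,r_q^+)\le C+C\e N_q^2+o(N_q^2).
\]
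Here we have taken $\phi\le1$, as we may. For small $\e$ this is a contradiction.
\end{proof}

We decrease $\delta_1$, if necessary, in the next proof.

\begin{Lemma}\label{limits}
Let $u_q$ be minimizers in $B_{20R_q}$ that are $\delta_1$-conical at all scales in $[\rho_q,R_q]$, where $\rho_q\to\infty$ and $R_q/\rho_q\to\infty$. Then every limit $v$ of $u_q(\rho_q\,\cdot)$ is the composition of $u_0$ with an isometry of $\R^3$.
\end{Lemma}

\begin{proof}
Fix a large $\lambda$ and work in the frame $Q_R$, where $R=\lambda\rho_q$. By Proposition \ref{decay}, \eqref{frames1} and \eqref{frames3}, the number $X$ of Lemma \ref{glue} is at most $C\rho_q^2/\lambda+o(\rho_q^2)$. Apply (ii) and (iii) of that lemma with $\delta=C\sqrt{\delta_1}$ and $\e^2=c_0$.

The inner layer, filled with $\U(\cdot-z)$, shows that $E(u_q;K_r)\le\Theta r^2+CX+CR$. Now keep $u_q$ in $K_r$, and continue it by the outer layer and then by $\U(\cdot-z)$. The resulting map has energy at most $16\Theta R^2+CX+CR$ in $K_{4R}$.

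Pass to the limit using (F1) and Lemma \ref{calib}(a). For some $\tilde Q_\lambda\in O(3)$, the normals of $v$ satisfy
\[
\sum c_{ij}\int_{B_\lambda}|\nu_{ij}-\tilde Q_\lambda n_{ij}|^2\,d\mathcal H^2\le C/\lambda .
\]
Let $\lambda\to\infty$ along a sequence on which $\tilde Q_\lambda$ converges. The second part of Lemma \ref{calib}(a) finishes the proof.
\end{proof}

\subsection{The expansion.}

\begin{proof}[Proof of Theorem \ref{main}]
By (F2), $u$ is $\delta_1$-conical at all large scales. We use nothing else about $u$. From now on constants may depend on $u$.

\emph{Step 1: bounded excess.} Letting $R\to\infty$ in Proposition \ref{decay} gives $X^*(r)\le C$. By \eqref{frames1}, $Q_r$ converges to some $Q$, with $|Q_r-Q|\le C/r$. Replace $u$ by $u\circ Q$. Then \eqref{frames3} gives
\begin{equation}\label{bounded}
X_r(u)\le C\qquad\text{for all large }r .
\end{equation}
By Lemma \ref{limits}, every blow-down is $u_0$ composed with an isometry. It is $\delta_1$-conical at every scale, so its vertex is at the origin. Thus $u$ is $o(1)$-conical. Since $Q_r\to I$, the map $u$ is within $o(r)$ of $u_0$ in $B_r$.

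Apply Lemma \ref{linear} with $N_q=1$ to any sequence $r_q\to\infty$. The limit has bounded Dirichlet integrals on dyadic annuli, so $\Omega=0$. Thus, along a subsequence,
\begin{equation}\label{loclim}
h_{ij}(r_qx)-z_q\cdot n_{ij}\to b\cdot n_{ij}\log|x|\qquad\text{in }L^1_{loc}(F_{ij}).
\end{equation}

\emph{Step 2: localization.} By \eqref{bounded}, Lemma \ref{locate} applies at every far point $te_k$ of an edge, with $\xi=C$ and $\rho_0=ct$. Call its center $a(t)$. Let $t\le t'\le2t$ and $D=|a(t)-a(t')|$. If $D$ is large, the cross-sections of $u$ at $t$ and $t'$ are close to different wells on a set of area $cD^2$. On the other hand, \eqref{split} gives
\[
\|u(t,\cdot)-u(t',\cdot)\|_{L^2(ct\Delta)}^2\le(t'-t)\iint|\pa_tu|^2\le Ct .
\]
So $D\le C\sqrt t$, and summing over dyadic scales gives $|a(t)|\le C\sqrt t$. Hence $u$ is localized with width $\ell=C\sqrt R$ at every large scale $R$.

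The heights are now defined for $\sigma\ge C\sqrt t$. Extend them to the whole faces by reflection in the variable $\sigma$. By \eqref{fib1} and \eqref{bounded}, on an annulus at scale $R$,
\begin{equation}\label{grad}
\int_{F_{ij}}|\nabla h|\le CR,\qquad\int_{\{\sigma<\ell\}}|\nabla h|\le CR^{3/4}.
\end{equation}
In particular \eqref{loclim} holds in $L^1$ on annuli, up to the edges.

\emph{Step 3: convergence of the constant.} In polar coordinates on the faces, let
\[
\mathbf m(r)=\N^{-1}\sum_{i<j}c_{ij}n_{ij}\int_0^{\theta_{ij}}h_{ij}(r,\theta)\,d\theta .
\]
Let $\zeta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. Put
\[
\omega(\lambda)=-\frac d{d\lambda}\zeta(\lambda^2),\qquad\bar{\mathbf m}(R)=\int\mathbf m(\lambda R)\,\omega(\lambda)\,d\lambda .
\]
Use Lemma \ref{laws}(a) with a field $Z$ that equals $z\,\zeta(t^2/R^2)$ in the tubes and $z\,\zeta((|x'|^2-\ell^2)/R^2)$ on the fibers. This field is adapted. By \eqref{grad}, replacing it by $z\,\zeta(|x|^2/R^2)$ and integrating over the whole faces changes the integral by $O(R^{-1/4})$. The result is
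\[
-\N\,R\,\bar{\mathbf m}'(R)=\sum_k\tau_ke_k+O(R^{-1/4}).
\]
Therefore $\bar{\mathbf m}(R)-b\log R$ converges as $R\to\infty$.

By \eqref{loclim}, $\bar{\mathbf m}(r_q)-z_q\to b\int\omega\log\lambda\,d\lambda$. Hence $z_q-b\log r_q$ tends to a vector $a$ that does not depend on the sequence. We conclude that
\begin{equation}\label{hlim}
h_{ij}(Rx)-n_{ij}\cdot(a+b\log|Rx|)\to0\qquad\text{in }L^1_{loc}(F_{ij})\ \text{ as }R\to\infty .
\end{equation}

\emph{Step 4: uniform convergence.} We work over $R$ times a compact subset of an open face. There $\int\chi\le C$. Interior estimates for the equation satisfied by $\nabla u$ give $|\nabla u|^2+|\nabla^2u|^2\le C\int_{B_1(x)}|\nabla u|^2$. Also $|W_u|^2\le CW$ on $\overline B_M$. By \eqref{fib1}, $\chi$ therefore agrees up to negligible errors with a uniformly Lipschitz function.

Around any point, choose a circle of radius $\rho\in(R^{1/4},R^{1/2})$ with $\rho\oint\chi\le C/\log R$. Then $\chi\le\e_0$ on the circle. By Lemma \ref{oned} and \eqref{fib1},
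\[
\oint\Big(\|u-U_{ij}(\cdot-h)\|_{L^2(ds)}^2+|\nabla h|^2\Big)\le C\oint\chi .
\]
Over the disc, compare $u$ with the following map. In a layer of unit width it interpolates linearly to $U_{ij}(s-h)$, and inside it equals $U_{ij}(s-\hat h)$, where $\hat h$ is harmonic with these boundary values. By \eqref{convex} and minimality, the integral of $\chi$ over the disc is at most $C\rho\oint\chi+o(1)=o(1)$. Thus $\sup\chi\to0$. By Lemma \ref{oned}, $u-U_{ij}(s-h)\to0$ uniformly on the fibers.

By \eqref{stress} and \eqref{fib2}, up to negligible errors, $\Delta h=\operatorname{div}\mathbf g$ with $|\mathbf g|\le C\chi$. On a disc of radius $cR$, the Newtonian potential of $\operatorname{div}\mathbf g$ is bounded by
\[
C\sup_{x'}\int\frac{|\mathbf g(\tilde x)|}{|x'-\tilde x|}\,d\tilde x\le C\|\mathbf g\|_\infty^{1/2}\|\mathbf g\|_1^{1/2}\to0 .
\]
So the left side of \eqref{hlim} is harmonic up to a uniformly small error, and it tends to zero locally uniformly.

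This proves \eqref{expansion} in the wedge, with $\log|x'|$ in place of $\log|x|$. The two logarithms differ by $o(1)$ when $|s|\le|x'|^{1/2}$. For larger $|s|$, and outside the wedge, all the maps involved tend to the same well.
\end{proof}

\section{Construction of a junction and of a suitable potential.}\label{construct}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $u_R$ minimize the energy among maps equal to $\U$ outside $K_R$. By \eqref{model}, (F1) and Lemma \ref{calib}(a), $u_R(R\,\cdot)\to u_0$.

Fix a small $\delta>0$. There is $C_1$ with the following property. If an isometric copy of $u_0$ agrees with $u_0$ in $B_{20}$ at distance more than $\delta$ from $\cone$, then its vertex lies in $B_{C_1\delta}$. Put $r_n=2^{-n}R/100$. Consider chains $x_0=0,x_1,\dots,x_N$ such that $r_N\ge1$, $|x_{n+1}-x_n|\le C_1\delta r_n$, and $u_R(x_n+\cdot)$ is $\delta$-conical at scale $r_n$ for each $n$. Take a longest chain. By (F2), $N\to\infty$ as $R\to\infty$.

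Since $|x_n-x_N|\le2C_1\delta r_n$, the map $u_R(x_N+\cdot)$ is $C\delta$-conical at all scales in $[r_N,r_1]$. We choose $\delta$ so that $C\delta\le\delta_1$.

Suppose $r_N\to\infty$ along a sequence. By Lemma \ref{limits}, a subsequence of $u_R(x_N+r_N\,\cdot)$ converges to an isometric copy of $u_0$. Its vertex $\bar x$ lies in $B_{C_1\delta}$. By (F2), the point $x_N+r_N\bar x$ then prolongs the chain, which is impossible.

So $r_N$ stays bounded. A subsequence of $u_R(x_N+\cdot)$ converges in $C^1_{loc}$ to an entire minimizer that is $\delta_1$-conical at all large scales. By Step 1 of the proof of Theorem \ref{main}, it is a quadruple junction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
\underline{A symmetric potential.} Let $W(u)=\omega(\min_i|u-p_i|)$, where $\omega$ is smooth and nondecreasing, equals $r^2/2$ near $0$, and is constant for $r\ge r_0$. If $r_0$ is small, the edges of the tetrahedron are the only shortest curves between the wells. Along an edge, the linearized operator splits into a scalar operator and two copies of $-\pa_s^2+\omega'(r)/r$. The scalar operator has kernel spanned by $U_{ij}'$, and the other two are positive. So (H1)--(H3) hold.

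\smallskip
\noindent\underline{The perturbation.} Now let $W$ be any potential as in the theorem. By symmetry its four line tensions have a common value $\tau$. Let $H$ be the closed half-space of points at least as close to $p_1$ as to $p_4$. It contains $p_1,p_2,p_3$. Folding $\R^3$ onto $H$ by reflection preserves the energy of any map. By uniqueness, $U_{12}$, $U_{13}$ and $U_{23}$ take their values in $H$.

Let $\Gamma$ be the union of the wells and the ranges of the six connections. The connection $U_{41}$ is an embedded curve. It does not meet $U_{42}$ or $U_{43}$ outside $P$. Otherwise we could exchange their initial parts, and uniqueness would make the two connections agree on a half-line, hence everywhere. So there is a small open ball $B$, disjoint from $H\cup P$, such that $\Gamma\cap B$ is a single arc of $U_{41}$.

Choose a smooth $\psi\ge0$ that is positive exactly on $B\setminus\Gamma$ and vanishes to infinite order elsewhere. Then $W+\lambda\psi$ satisfies (H1)--(H3) with the same connections. Let $\tau_k(\lambda)\ge\tau$ be its line tensions.

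For the edge $k=4$, the map $\mathcal Y$ in the proof of Lemma \ref{planar} can be taken with values in $H$. Folding any competitor into $H$, where $\psi=0$, shows that $\tau_4(\lambda)=\tau$.

Let $V\in\mathcal V_2$ attain $\tau_2(\lambda)$. Then
\[
\tau_2(\lambda)\ge\tau+\lambda\int\psi(V)\,dy .
\]
Suppose the integral vanishes. Then $V$ takes its values in the closed set $(\R^3\setminus B)\cup\Gamma$. Collapsing $\R^3\setminus B$ to a point maps this set continuously onto a circle. On the boundary of a large triangle, $V$ is uniformly close to the loop formed by $U_{41}$, $U_{13}$ and $U_{34}$, which goes once around that circle. This is impossible, because $V$ is continuous on the whole triangle.

Hence $\tau_2(\lambda)>\tau_4(\lambda)$. The four facets have equal areas, so $b\ne0$.
\end{proof}

\begin{thebibliography}{AAD}

\bibitem[AS]{AS} A. Adimurthi and P. Sternberg, \emph{Local minimizers in 3d of vector Allen--Cahn with a quadruple junction}, arXiv:2502.17687.

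\bibitem[AAD]{AAD} N. D. Alikakos, P. Antonopoulos and A. Damialis, \emph{Plateau angle conditions for the vector-valued Allen--Cahn equation}, SIAM J. Math. Anal. 45 (2013); arXiv:1210.0231.

\bibitem[AF]{AF} N. D. Alikakos and G. Fusco, \emph{Density estimates for vector minimizers and applications}, Discrete Contin. Dyn. Syst. 35 (2015); arXiv:1403.7608.

\bibitem[AFG]{AFG} N. D. Alikakos, G. Fusco and Z. Geng, \emph{On the planar four-junction solution to a vector-valued Allen--Cahn system}, arXiv:2611.20042.

\bibitem[AFS]{AFS} N. D. Alikakos, G. Fusco and P. Smyrnelis, \emph{Elliptic systems of phase transition type}, Birkh\"auser, 2018.

\bibitem[AG]{AG} N. D. Alikakos and Z. Geng, \emph{On the triple junction problem without symmetry hypotheses}, Arch. Ration. Mech. Anal. 248 (2024); arXiv:2210.17134.

\bibitem[Ba]{Ba} S. Baldo, \emph{Minimal interface criterion for phase transitions in mixtures of Cahn--Hilliard fluids}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).

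\bibitem[CES]{CES} M. Colombo, N. Edelen and L. Spolaor, \emph{The singular set of minimal surfaces near polyhedral cones}, J. Differential Geom. 120 (2022).

\bibitem[G1]{G1} Z. Geng, \emph{Uniqueness of the blow-down limit for triple junction problem}, arXiv:2404.02859.

\bibitem[G2]{G2} Z. Geng, \emph{Rigidity results for a triple junction solution of Allen--Cahn system}, arXiv:2412.02954.

\bibitem[Gu]{Gui} C. Gui, \emph{Hamiltonian identities for elliptic partial differential equations}, J. Funct. Anal. 254 (2008).

\bibitem[GS]{GS} C. Gui and M. Schatzman, \emph{Symmetric quadruple phase transitions}, Indiana Univ. Math. J. 57 (2008).

\bibitem[KR]{KR} V. V. Krotov and A. I. Rusanov, \emph{Line tension and capillary pressure in foams}, Mendeleev Commun. (1998).

\bibitem[LM]{LM} G. Lawlor and F. Morgan, \emph{Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms}, Pacific J. Math. 166 (1994).

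\bibitem[SS]{SS} \'E. Sandier and P. Sternberg, \emph{Allen--Cahn solutions with triple junction structure at infinity}, Comm. Pure Appl. Math. 77 (2024); arXiv:2305.13474.

\bibitem[Sc]{Sch} M. Schatzman, \emph{Asymmetric heteroclinic double layers}, ESAIM Control Optim. Calc. Var. 8 (2002).

\bibitem[SvH]{SvH} Y. Shenfeld and R. van Handel, \emph{The extremals of Minkowski's quadratic inequality}, Duke Math. J. 171 (2022).

\bibitem[Si]{Si} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).

\bibitem[T]{T} J. E. Taylor, \emph{The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces}, Ann. of Math. 103 (1976).

\end{thebibliography}

\end{document}
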